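\documentclass[12pt]{amsart}

\usepackage{parskip}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}

\makeatletter
\def\thm@space@setup{\thm@preskip=\parskip \thm@postskip=0pt}
\makeatother

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{construction}[thm]{Construction}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ol}{\overline}
\newcommand{\Vlog}{V_{\mathrm{log}}}
\newcommand{\Vhar}{V_{\mathrm{har}}}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Harmonic and logharmonic polynomials]{The maximal valence of harmonic and logharmonic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

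\begin{abstract}
Let $p$, $q$ be polynomials of degrees $n\geq m\geq1$, and let $d=\gcd(n,m)$. We prove that the maximal valence of the logharmonic polynomial $p(z)\overline{q(z)}$ is exactly $nm+2n-d$ whenever $n>m(m-1)$, and that it exceeds this number by at most $2m$ in the remaining cases. The case $m=1$ is the sharp bound $3n-1$ of \cite{KLP} and \cite{LL}. We also prove that the maximal valence of the harmonic polynomial $p(z)+\overline{q(z)}$ is exactly $nm+2n-m-d$ for all $n>m$. This solves Sheil-Small's valence problem.
\end{abstract}

\maketitle

\section{Introduction}

The valence of a map is the largest number of preimages of a point. For a polynomial in $z$ it is the degree, but for polynomials in $z$ and $\ol z$ it depends delicately on the coefficients. Two classes have received particular attention: harmonic polynomials $p(z)+\ol{q(z)}$ and logharmonic polynomials $p(z)\ol{q(z)}$. The history of both is surveyed in \cite[Section 1]{KLP}. Throughout the paper we write
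\[ n:=\deg p,\qquad m:=\deg q,\qquad d:=\gcd(n,m). \]

We begin with the logharmonic class, where by conjugation we may assume $n\geq m\geq1$. Let $\Vlog(n,m)$ be the maximal number of solutions of $p(z)\ol{q(z)}=w$, taken over all $w\in\C$ and all $p$, $q$ that are not constant multiples of each other. Hengartner asked in 2000 for the value of $\Vlog(n,m)$. Khavinson, Lundberg and Perry \cite{KLP} proved that $\Vlog(n,m)\leq n^2+m^2$ and that $\Vlog(n,1)\leq 3n-1$. Lazebnik and Lundberg \cite{LL} showed that the second bound is attained, which settled a conjecture of Bshouty and Hengartner.

\begin{thm}[\cite{KLP}, \cite{LL}]\label{thm:LL}
For each $n>1$ we have $\Vlog(n,1)=3n-1$.
\end{thm}

Both halves of Theorem \ref{thm:LL} were proved by iterating an anti-rational map, which is available only when $q$ is linear. For general $m$, a bound that is linear in $n$ was found recently by a topological method.

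\begin{thm}[Lundberg, Rosen, Zhang \cite{LRZ}]\label{thm:LRZ}
A polynomial of degree $n$ in $z$ and degree $m$ in $\ol z$, with $n>m\geq1$, has either infinitely many zeros or at most $(4m+1)n-5m$.
\end{thm}

Among all polynomials in $z$ and $\ol z$, the coefficient $4m+1$ is optimal \cite{LRZ}. We show that for logharmonic polynomials the optimal coefficient is $m+2$. In fact, for each $m$ we answer Hengartner's question exactly for all but finitely many $n$.

\begin{thm}\label{thm:exact}
If $m\geq1$ and $n>m(m-1)$, then
\[ \Vlog(n,m)=nm+2n-d. \]
\end{thm}

Theorem \ref{thm:LL} is the case $m=1$. For the degrees not covered by Theorem \ref{thm:exact} we determine $\Vlog$ up to a lower order term.

\begin{thm}\label{thm:general}
For all $n\geq m\geq1$ we have
\[ nm+2n-d\leq \Vlog(n,m)\leq nm+2n-d+2m. \]
\end{thm}

In particular, $\Vlog$ grows quadratically when $m$ is proportional to $n$, as predicted in \cite{KLP}.

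\begin{rem}
The hypothesis of Theorem \ref{thm:exact} cannot simply be dropped: the formula gives $6$ for $n=m=2$, whereas $\Vlog(2,2)=8$ (Proposition \ref{prop:22}). With this value, Hengartner's problem is completely solved for $m\leq2$. For $m\geq3$ and $m\leq n\leq m(m-1)$ we do not determine the exact value.
\end{rem}

We now turn to the harmonic class. For $n>m\geq1$, let $\Vhar(n,m)$ be the maximal number of zeros of $p(z)+\ol{q(z)}$. Sheil-Small's valence problem asks for this number. Wilmshurst \cite{W} proved that $\Vhar(n,m)\leq n^2$, with equality for $m=n-1$, and conjectured the value $3n-2+m(m-1)$. For $m=1$ this was confirmed by Khavinson and \'Swi\c{a}tek \cite{KS} and Geyer \cite{G}. Lee, Lerario and Lundberg \cite{LLL} disproved it in general and conjectured the upper bound $2m(n-1)+n$. Further examples appear in \cite{LS} and \cite{Lu}; the latter gives $\Vhar(n,m)\geq n\sqrt m$. Here our method gives a complete answer.

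\begin{thm}\label{thm:harmonic}
For all $n>m\geq1$ we have
\[ \Vhar(n,m)=nm+2n-m-d. \]
\end{thm}

Theorem \ref{thm:harmonic} implies the conjectured bound of \cite{LLL}. The true value exceeds Wilmshurst's by $(m-1)(n-m-1)-(d-1)$, so his formula is correct precisely when $m=1$, $m=n-1$, or $(n,m)=(4,2)$.

The lower bounds in all three theorems come from one explicit family. Let $T_n$ be the Chebyshev polynomial, defined by $T_n(\cos\theta)=\cos n\theta$.

\begin{thm}\label{thm:examples}
Let $n\geq m\geq1$. For all small $\varepsilon>0$, the harmonic polynomial
\[ \varepsilon T_n(z)+i(z-1)^m+\ol{i(z-1)^m} \]
has at least $nm+2n-m-d$ zeros, all isolated. Moreover, $\Vlog(n,m)\geq nm+2n-d$.
\end{thm}

We prove Theorem \ref{thm:examples} in Section \ref{sec:examples}. The examples develop Wilmshurst's idea of crossing two pencils of lines \cite{W}, which also appears in work of Orevkov and Pakovich on lemniscates \cite{OP}. As in \cite{LL}, we obtain the logharmonic examples by perturbing harmonic ones.

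Our upper bounds start from the idea of \cite{LRZ}. There the complexified equation is mapped to the symmetric square of the sphere, its non-real solutions become positive double points of a surface, and the Thom conjecture \cite{KM} forces many such double points. We add two ingredients. First, our surfaces have genus zero, and their remaining double points are negative and can be discarded at no cost. Second, we keep track of how the surface is knotted at infinity. In the harmonic case, Rudolph's slice-Bennequin inequality \cite{R} then gives the sharp bound (Section \ref{sec:harmonic}). In the logharmonic case, some components of the link at infinity are oriented backwards. We deal with them by passing to branched covers (Section \ref{sec:general}), or, to get the sharp bound, by gluing the surface into an explicit rational curve (Section \ref{sec:exact}).

\section{Proof of Theorem \ref{thm:examples}}\label{sec:examples}

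A solution of $F(z)=w$ is \emph{nonsingular} if the real Jacobian of $F$ does not vanish there. Such solutions persist under $C^1$-small perturbations of $F$. The following lemma is of a familiar kind; compare \cite{KS}, \cite[Proposition 3]{BE} and \cite[Section 3]{LRZ}.

\begin{lem}\label{lem:regular}
Let $p$, $q$ be nonconstant polynomials. Suppose that either $F=p+\ol q$ with $p+q$ nonconstant, or $F=p\ol q$ and $w\neq0$. If $F=w$ has $N$ isolated solutions, then there are $w'$ arbitrarily close to $w$ for which $F=w'$ has at least $N$ nonsingular solutions.
\end{lem}

\begin{proof}
Near one of the $N$ solutions $z_0$, let $u+iv$ denote $F-w$ in the first case, and the branch of $\log(F/w)$ vanishing at $z_0$ in the second. Then $u$ and $v$ are harmonic and $u$ is nonconstant. Hence $\{u=0\}$ contains at least two analytic arcs issuing from $z_0$, and $\nabla u\neq0$ on these arcs near $z_0$, except possibly at $z_0$.

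Since $z_0$ is isolated, $v$ does not vanish identically on either arc. By analyticity, its derivative along the arc is nonzero at all points near $z_0$ other than $z_0$. So for every small $t>0$, each arc carries a nonsingular solution of $u+iv=it$ or of $u+iv=-it$. In total this gives $2N$ nonsingular solutions, and one of the two signs accounts for at least $N$ of them. Take $w'=w\pm it$ or $w'=we^{\pm it}$ accordingly.
\end{proof}

\begin{prop}\label{prop:harmex}
Let $n\geq m\geq1$. For small $\varepsilon>0$, the function
\[ F(z):=\varepsilon T_n(z)-2\im (z-1)^m \]
has at least $nm+2n-m-d$ zeros, and all of its zeros are isolated.
\end{prop}

\begin{proof}
The zeros lie on the set $\{\im T_n=0\}$. This set consists of the real axis and the pairwise disjoint curves
\[ z_k(s):=\cos\theta_k\cosh s+i\sin\theta_k\sinh s,\qquad s\in\R,\quad \theta_k:=\frac{k\pi}{n},\quad 1\leq k\leq n-1. \]
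On the real axis $F=\varepsilon T_n$ has $n$ zeros, none of which is one of the points $z_k(0)=\cos\theta_k$. On the $k$th curve,
\[ F(z_k(s))=(-1)^k\varepsilon\cosh ns-2h_k(s),\qquad h_k(s):=\im\,(z_k(s)-1)^m, \]
and $h_k$ is an odd function.

As $s$ runs from $0$ to $\infty$, the angle $\varphi(s):=\arg(z_k(s)-1)$ moves continuously from $\pi$ to the limit $\theta_k$, and $h_k$ has the sign of $\sin m\varphi$. Let $J_k$ be the number of integers $j$ with $\theta_k<j\pi/m<\pi$. Then $h_k$ takes nonzero values of alternating sign at some points $0<s_0<\dots<s_{J_k}$. Being odd, it alternates at the $2J_k+2$ points
\[ -s_{J_k}<\dots<-s_0<s_0<\dots<s_{J_k}. \]
For small $\varepsilon$, so does $F\circ z_k$. This gives $2J_k+1$ zeros in $(-s_{J_k},s_{J_k})$.

Next, $h_k(s)=o(\cosh ns)$ as $|s|\to\infty$. This is clear for $m<n$, and for $m=n$ it holds because $\sin n\theta_k=0$. Thus $F\circ z_k$ has the same sign near $+\infty$ and near $-\infty$. It has opposite signs at $\pm s_{J_k}$, so there is one more zero.

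The sum of the $J_k$ counts the pairs $(k,j)$ with $0<k/n<j/m<1$. Among the $(n-1)(m-1)$ pairs with $0<k<n$ and $0<j<m$, exactly $d-1$ have $k/n=j/m$. The symmetry $(k,j)\mapsto(n-k,m-j)$ splits the others evenly. So the number of zeros is at least
\[ n+\sum_{k=1}^{n-1}(2J_k+2)=n+2(n-1)+(n-1)(m-1)-(d-1)=nm+2n-m-d. \]
Finally, $F$ is real-analytic and not identically zero along each of the $n$ curves considered, so its zeros are isolated.
\end{proof}

\begin{prop}\label{prop:logex}
For $n\geq m\geq1$ we have $\Vlog(n,m)\geq nm+2n-d$.
\end{prop}

\begin{proof}
Let $P=\varepsilon T_n+i(z-1)^m$ and $Q=i(z-1)^m$, with leading coefficients $\alpha$ and $\beta$. By Proposition \ref{prop:harmex} and Lemma \ref{lem:regular}, after adding a constant to $P$ we may assume that $P+\ol Q$ has at least $nm+2n-m-d$ nonsingular zeros. For $t>0$ put
\[ p:=1+tP,\qquad q:=1+tQ. \]
The equation $p\ol q=1$ reads $P+\ol Q+tP\ol Q=0$. Hence for small $t$ it has at least $nm+2n-m-d$ solutions in a fixed bounded set. To find $m$ more, substitute $z=t^{-1/m}\zeta$ and let $t\to0$, so that $q\to1+\beta\zeta^m$.

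If $n>m$, then $1/p\to0$ locally uniformly on $\zeta\neq0$. The equation $\ol q-1/p=0$ therefore has a solution near each of the $m$ simple zeros of $1+\beta\zeta^m$.

If $n=m$, the limiting equation is $(1+\alpha\zeta^n)\ol{(1+\beta\zeta^n)}=1$. In terms of $v=\zeta^{-n}$ it becomes
\[ \ol\beta v+\alpha\ol v+\alpha\ol\beta=0. \]
Here $\alpha=2^{n-1}\varepsilon+i$ and $\beta=i$, so $|\alpha|\neq|\beta|$. Thus there is a unique solution $v$, and it is nonzero and nonsingular. It gives $n=m$ nonsingular solutions $\zeta\neq0$, which persist for small $t$. Also, $p=cq$ would force $c=\alpha/\beta\neq1$ and $1-c=t(cQ-P)$, which fails for small $t$.

In both cases the $m$ new solutions $z$ tend to $\infty$ as $t\to0$, so they are distinct from the earlier ones.
\end{proof}

Theorem \ref{thm:examples} follows from Propositions \ref{prop:harmex} and \ref{prop:logex}. It remains to prove the upper bounds.

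\section{Proof of Theorem \ref{thm:harmonic}}\label{sec:harmonic}

We first collect the topological tools. We then associate a surface to a harmonic or logharmonic equation, treating the two cases together for later use.

\begin{definition}
A \emph{crossing} of an immersion is an unordered pair of distinct points with the same image. A \emph{nodal surface} in an oriented $4$-manifold is a smooth immersion of a compact oriented surface with finitely many crossings, all interior and transverse. Each crossing has a sign, namely the intersection sign of its two sheets. Genus and Euler characteristic always refer to the source.
\end{definition}

The one deep result we need is the following extension of the theorem of Kronheimer and Mrowka \cite{KM}.

\begin{thm}[Ozsv\'ath, Szab\'o {\cite[Theorem 1.1]{OS}}]\label{thm:OS}
A connected embedded symplectic surface in a closed symplectic $4$-manifold has the least genus among closed connected oriented smoothly embedded surfaces in its homology class.
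\end{thm}

The next two lemmas are known consequences, and we include the short proofs. For the first, compare \cite{FS} and \cite[Theorem 3.1]{KO}.

\begin{lem}\label{lem:thom}
Let $X$ be $\CP^2$ blown up at finitely many points, and let $C\subset X$ be a smooth connected complex curve. If a closed connected nodal surface $S$ with $\nu$ positive crossings is homologous to $C$, then
\[ \operatorname{genus}(S)+\nu\geq\operatorname{genus}(C). \]
\end{lem}

\begin{proof}
After a perturbation, $S$ has only double points, and none lies on $C$. After a local isotopy, the two sheets at a negative double point are the axes of a holomorphic chart, one of them with reversed orientation. Blow up each such point. The sheets become disjoint and meet the exceptional curve with opposite signs, so the new surface is still homologous to $C$. Now replace the two sheets at each positive double point by an annulus. This raises the genus by $\nu$ and gives an embedded surface in a K\"ahler manifold, to which Theorem \ref{thm:OS} applies.
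\end{proof}

\begin{notation}
Let $D=\{|x|\leq R,\ |y|\leq R'\}\subset\C^2$ be a polydisc. It is a $4$-ball, whose boundary consists of the two solid tori $|x|=R$ and $|y|=R'$; we call these its \emph{faces}. Consider a closed braid in the face $|x|=R$ with strands $y_1(x),\dots,y_k(x)$. Its \emph{exponent sum} in the standard generators $\sigma_1,\dots,\sigma_{k-1}$ equals the winding number of $\prod_{j\neq j'}(y_j-y_{j'})$ as $x$ goes once around the circle.
\end{notation}

\begin{rem}\label{rem:delta}
We use three standard facts about the $\delta$-invariant of a plane curve singularity (see \cite{GLS}).
\begin{enumerate}
\item For an irreducible rational curve in a smooth projective surface, the $\delta$-invariants of the singular points add up to the arithmetic genus.
\item A small perturbation of the parametrization, supported near a singular point, replaces that point by $\delta$ transverse positive crossings.
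\item For an injective holomorphic germ $\xi\mapsto(\xi^n,y(\xi))$ at the origin, $2\delta+n-1$ is the order of the discriminant. It is therefore the exponent sum of the closed braid lying over a small circle $|x|=r$.
\end{enumerate}
\end{rem}

For embedded surfaces the following inequality is due to Rudolph \cite{R}, and we follow his argument.

\begin{lem}[Slice-Bennequin inequality]\label{lem:SB}
Let $S$ be a nodal surface in the $4$-ball with no closed components and with $\nu$ positive crossings. If $\partial S$ is isotopic to a closed braid with $k$ strands and exponent sum $e$, then
\[ 2\nu-\chi(S)\geq e-k. \]
\end{lem}

\begin{proof}
Inserting a letter $\sigma_j$ into the braid word amounts to attaching a band to $S$ in a collar. This raises both sides of the inequality by one. By such insertions we can cancel all inverse letters and then complete the word to $(\sigma_1\cdots\sigma_{k-1})^l$, with $l>k$ coprime to $k$. So we may assume that $\partial S$ is the link of the rational curve $y^k=x^l$ at the origin, where $\delta=(k-1)(l-1)/2$. In particular $S$ is connected.

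Cut a small ball about the origin out of the projective closure of this curve, and glue in $S$. Perturb any other singular point into positive crossings. The result is a closed nodal surface of degree $l$ with $\nu+(l-1)(l-2)/2-\delta$ positive crossings. Lemma \ref{lem:thom} gives $\operatorname{genus}(S)+\nu\geq\delta$. Hence $2\nu-\chi(S)\geq2\delta-1=l(k-1)-k=e-k$.
\end{proof}

\begin{definition}
Let $n,l\geq1$. A curve in the face $|x|=R$ has \emph{type $(n,l)$} if it has the form
\[ x=Re^{in\theta},\qquad y=ae^{il\theta}\bigl(1+\phi(\theta)\bigr),\qquad \theta\in\R/2\pi\mathbb Z, \]
where $a\neq0$ and $\phi$ is smooth with $|\phi|\leq1/(2n)$. If $\gcd(n,l)>1$, we also require that $|\phi(\theta)-ce^{i\theta}|\leq|c|/(2n)$ for some constant $c\neq0$.
\end{definition}

\begin{lem}\label{lem:type}
A curve of type $(n,l)$ is a closed braid with $n$ strands and exponent sum $(n-1)l+\gcd(n,l)-1$. Any two curves of type $(n,l)$ are isotopic within the face.
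\end{lem}

\begin{proof}
Let $\omega=e^{i\tau}\neq1$ be an $n$th root of unity. Then
\[ y(\theta+\tau)-y(\theta)=ae^{il\theta}\bigl[(\omega^l-1)+\omega^l\phi(\theta+\tau)-\phi(\theta)\bigr]. \]
Every $n$th root of unity other than $1$ is at distance at least $4/n$ from $1$. So if $\omega^l\neq1$, the bracket is nonvanishing with winding number $0$. If $\omega^l=1$, which happens for $\gcd(n,l)-1$ values of $\omega$, the bracket is within $|c|/n$ of $c(\omega-1)e^{i\theta}$. It is then nonvanishing with winding number $1$. Summing over $\omega$ gives the first assertion.

For the second, scale down $a$, $\phi$ and $c$, and deform $\phi$ linearly to $ce^{i\theta}$ (or to $0$ if $\gcd(n,l)=1$). Then move $a$ and $c$ through small nonzero values. The curve remains of type $(n,l)$ throughout.
\end{proof}

We now come to the equations. By the \emph{harmonic case} we mean $p+\ol q=w$ with $n>m$. By the \emph{logharmonic case} we mean $p\ol q=w$ with $n\geq m$, with $p$ not a constant multiple of $q$, and with $w\neq0$. (For $w=0$ there are at most $n+m\leq nm+2n-d$ solutions.) In both cases the number of solutions is finite, by \cite{W} and \cite{KLP}.

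\begin{notation}
Write $f^*(\zeta):=\ol{f(\ol\zeta)}$. Put $g:=-q$ in the harmonic case and $g:=1/q$ in the logharmonic case. After absorbing $w$ into $p$, the equation becomes
\begin{equation}\label{eq:main}
p(z)=\ol{g(z)}.
\end{equation}
Its complexification is the system
\begin{equation}\label{eq:system}
p(z)=g^*(\zeta),\qquad g(z)=p^*(\zeta).
\end{equation}
\end{notation}

\begin{prop}\label{prop:generic}
Without changing the degrees or decreasing the number of solutions of \eqref{eq:main}, we may assume the following.
\begin{itemize}
\item[(G1)] The zeros of $p$ and the zeros of $q$ have different centroids. In the logharmonic case, the zeros of $pq$ are simple.
\item[(G2)] The map $z\mapsto(p(z),q(z))$ is an immersion with finitely many crossings, all transverse. No point of a crossing solves \eqref{eq:main}, and in the logharmonic case no such point is a zero of $pq$.
\item[(G3)] The Jacobian of \eqref{eq:system} is nonzero at each of its solutions.
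\end{itemize}
\end{prop}

\begin{proof}
By Lemma \ref{lem:regular}, it suffices to achieve (G1)--(G3) by arbitrarily small changes of $p$, $q$ and $w$. First translate the variable of $q$ so that the centroids differ.

Next replace $q$ by $q+cz$. For all but finitely many $c$, the derivatives $p'$ and $q'+c$ have no common zero. The crossings correspond to the points of the curve $\{(z,z'):z\neq z',\ p(z)=p(z')\}$ at which
\[ \frac{q(z)-q(z')}{z-z'}=-c. \]
They are transverse, and hence finite in number, provided that $-c$ is a regular value of the left side on the smooth part of the curve and is not its value at one of the finitely many singular points. This holds for almost every $c$.

Adding constants to $p$ and $q$ does not change the crossings. Small generic constants make the zeros of $pq$ simple and distinct from the points of the crossings.

Finally, consider the polynomial map sending $(z,\zeta)$ to
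\[ \bigl(p(z)+q^*(\zeta),\ q(z)+p^*(\zeta)\bigr)\quad\text{or}\quad\bigl(p(z)q^*(\zeta),\ q(z)p^*(\zeta)\bigr), \]
according to the case. Its critical values lie in a proper algebraic subset of $\C^2$, which cannot contain an open piece of $\{(w,\ol w):w\in\C\}$. So we may move $w$ slightly to make $(w,\ol w)$ a regular value, and at the same time ensure that no point of a crossing is a solution. Absorbing $w$ into $p$ completes the proof.
\end{proof}

From now on we assume (G1)--(G3), and $N$ denotes the number of solutions of \eqref{eq:main}. The following map is an affine version of the one used in \cite{LRZ}.

\begin{construction}
On the set where $g$ is finite, define
\[ \Phi(z)=(x(z),y(z)):=\bigl(p(z)+\ol{g(z)},\ p(z)\ol{g(z)}\bigr)\in\C^2. \]
Thus $\Phi(z)$ records the unordered pair $\{p(z),\ol{g(z)}\}$.
\end{construction}

\begin{prop}\label{prop:crossings}
The map $\Phi$ is an immersion with finitely many crossings, all transverse. The number $\nu$ of positive crossings satisfies
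\begin{equation}\label{eq:bezout}
N+2\nu\leq\begin{cases} n^2&\text{in the harmonic case,}\\ n^2+m^2&\text{in the logharmonic case.}\end{cases}
\end{equation}
In the logharmonic case no crossing lies on the line $y=0$.
\end{prop}

\begin{proof}
The map $(a,b)\mapsto(a+b,ab)$ is locally biholomorphic where $a\neq b$. So by (G2), $\Phi$ is an immersion away from the solutions of \eqref{eq:main}. If $z$ solves \eqref{eq:main}, then $(z,\ol z)$ solves \eqref{eq:system}, and (G3) gives $|p'(z)|\neq|g'(z)|$. Hence $x=p+\ol g$ is a local diffeomorphism there.

Suppose that $\Phi(z)=\Phi(z')$ with $z\neq z'$. There are two possibilities:
\[ \text{(I)}\ \ p(z)=p(z'),\ g(z)=g(z');\qquad\quad \text{(II)}\ \ p(z)=\ol{g(z')},\ p(z')=\ol{g(z)}. \]
If $p(z)=\ol{g(z)}$, then (I) holds and (G2) is violated. So $p(z)\neq\ol{g(z)}$, and exactly one of (I), (II) holds. Near $\Phi(z)$ we may then use the coordinates $(a,\ol b)$, with $a$ close to $p(z)$. These coordinates reverse the orientation of $\C^2$, and in them the sheet through $z$ is the holomorphic curve $t\mapsto(p(t),g(t))$.

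In case (I) the sheet through $z'$ has the same form. The two sheets are transverse by (G2) and meet positively in the new coordinates, so the crossing is negative. In case (II) the sheet through $z'$ is $t\mapsto(g^*(\ol t),p^*(\ol t))$, a holomorphic curve with reversed orientation. The two sheets are transverse by (G3) and meet negatively in the new coordinates, so the crossing is positive.

Each positive crossing gives two solutions $(z,\ol{z'})$ and $(z',\ol z)$ of \eqref{eq:system}, and each solution of \eqref{eq:main} gives one. All these solutions are distinct, and they are isolated by (G3). In the harmonic case, \eqref{eq:system} consists of two equations of degree $n$. In the logharmonic case it reads $p(z)q^*(\zeta)=q(z)p^*(\zeta)=1$, with bidegrees $(n,m)$ and $(m,n)$. B\'ezout's theorem in $\CP^2$, respectively in $\CP^1\times\CP^1$, gives \eqref{eq:bezout}.

In the logharmonic case $y$ vanishes only at the zeros of $p$. These do not occur in (I) by (G2), and they do not occur in (II) because $g\neq0$.
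\end{proof}

\begin{notation}
In the logharmonic case, let $b_1,\dots,b_m$ be the zeros of $q$ and put $w_j:=p(b_j)$. By (G1) and (G2), the $w_j$ are nonzero and distinct. Fix $0<\rho<\min_j|w_j|$, and let $\ell_j$ be the line $y=w_jx$. For large $R$, set
\[ D:=\begin{cases}\{|x|\leq R,\ |y|\leq R^2\}&\text{in the harmonic case,}\\ \{|x|\leq R,\ |y|\leq\rho R\}&\text{in the logharmonic case.}\end{cases} \]
Let $S:=\Phi^{-1}(D)$, regarded through $\Phi$ as a nodal surface in $D$. We take $R$ so large that the interior of $S$ contains all the crossings and all the zeros of $p$.
\end{notation}

\begin{prop}\label{prop:ends}
For large $R$ the following hold.
\begin{enumerate}
\item In the harmonic case, $S$ is a disc, and its boundary is a curve of type $(n,n-m)$.
\item In the logharmonic case, $S$ is a disc with $m$ holes. Its outer boundary is a curve $K$ of type $(n,n+m)$ in the face $|x|=R$. The other $m$ boundary curves lie in the face $|y|=\rho R$, and are jointly isotopic in that face to the circles $\partial(\ell_j\cap D)$ with reversed orientation.
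\end{enumerate}
\end{prop}

\begin{proof}
Let $z_p$ and $z_q$ be the centroids in (G1). Near $\infty$ there is a holomorphic coordinate $u=\lambda(z-z_p)+O(1/z)$ in which $p=u^n$. In this coordinate,
\[ q=\beta u^m\bigl(1+c/u+O(u^{-2})\bigr),\qquad \beta\neq0,\quad c=m\lambda(z_p-z_q)\neq0. \]
In the rest of the proof, upper signs refer to the harmonic case and lower signs to the logharmonic case. Put $s:=n\mp m\geq1$. Then $x=u^n(1+E)$, where $E=\ol g/p=O(|u|^{-s})$ and $\nabla E=O(|u|^{-s-1})$. So $\xi:=u(1+E)^{1/n}$ is a smooth orientation-preserving coordinate near $\infty$, and
\[ x=\xi^n,\qquad y=a\,\xi^n\,\ol\xi^{\,\pm m}\Bigl(1\pm\ol c/\ol\xi+O\bigl(|\xi|^{-\min(s,2)}\bigr)\Bigr),\qquad a\neq0. \]
We have $\gcd(n,s)=d$, so $s\geq2$ whenever $d>1$. Putting $\xi=R^{1/n}e^{i\theta}$ therefore gives a curve of type $(n,s)$ for large $R$. As $z\to\infty$ we have $|y|=o(|x|^2)$ in the harmonic case and $|y|=o(|x|)$ in the logharmonic case. Hence this end leaves $D$ through the face $|x|=R$. This proves (1).

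In the logharmonic case there are further ends at the points $b_j$. As $z\to b_j$ we have $y\to\infty$ and $y/x=p/(1+p\ol q)\to w_j$. Since $|w_j|>\rho$, this end leaves $D$ through the face $|y|=\rho R$. Moreover $1/y=\ol q/p$ is an orientation-reversing local coordinate at $b_j$. So the corresponding boundary curve of $S$ is a graph $x=(y/w_j)(1+o(1))$ over the circle $|y|=\rho R$, along which $y$ turns once clockwise. This proves (2).
\end{proof}

We can now finish the proof of Theorem \ref{thm:harmonic}. In the harmonic case $\chi(S)=1$. By Proposition \ref{prop:ends} and Lemma \ref{lem:type}, $\partial S$ is a closed braid with $n$ strands and exponent sum $(n-1)(n-m)+d-1$. Lemma \ref{lem:SB} gives
\[ 2\nu-1\geq(n-1)(n-m)+d-1-n, \]
that is, $2\nu\geq n^2-nm-2n+m+d$. By \eqref{eq:bezout},
\[ N\leq n^2-2\nu\leq nm+2n-m-d. \]
Theorem \ref{thm:examples} shows that this bound is attained. \qed

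\section{Proof of Theorem \ref{thm:general}}\label{sec:general}

In this section and the next we are in the logharmonic case. Applied directly to $S$, Lemma \ref{lem:SB} gives a bound that is weaker than we want by $2m$. We make this loss negligible by passing to covers of high degree.

\begin{construction}
For $k\geq1$, let
\[ S_k:=\{(z,\eta)\in S\times\C:\eta^k=y(z)\}, \]
and map $S_k$ into the polydisc $\{|x|\leq R,\ |\eta|^k\leq\rho R\}$ by $(z,\eta)\mapsto(x(z),\eta)$.
\end{construction}

\begin{prop}\label{prop:cover}
The surface $S_k$ is nodal, has no closed components, and has $k\nu$ positive crossings. Moreover,
\[ -\chi(S_k)=k(m-1)+(k-1)n. \]
\end{prop}

\begin{proof}
The function $y=p/\ol q$ vanishes exactly at the $n$ simple zeros of $p$, and it is an orientation-preserving local diffeomorphism at each of them. So $S_k$ is a smooth $k$-sheeted cover of $S$, totally branched over $n$ points. Since $S$ is connected with $\chi(S)=1-m$, this gives the formula for $\chi(S_k)$ and the absence of closed components.

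At the branch points $\eta$ is a local coordinate on $S_k$. Elsewhere our map is a lift of $\Phi$ under the local biholomorphism $(x,\eta)\mapsto(x,\eta^k)$. Hence it is an immersion. No crossing of $\Phi$ lies on $y=0$, so each one lifts to $k$ crossings of the same sign, and there are no other crossings.
\end{proof}

\begin{prop}\label{prop:coverlink}
The link $\partial S_k$ is isotopic to a closed braid with $kn+m$ strands and exponent sum
\[ e=k(n^2+m^2-nm-m+d-1)-(n+m). \]
\end{prop}

\begin{proof}
Let $y_1,\dots,y_n$ be the strands of $K$. The part of $\partial S_k$ over $K$ is a closed braid in the face $|x|=R$, whose $kn$ strands are the roots $\eta$ of $\prod_j(\eta^k-y_j)$. Up to a nonzero constant, the discriminant of this polynomial is
\[ \prod_jy_j^{\,k-1}\prod_{j\neq j'}(y_j-y_{j'})^k. \]
The product $\prod_jy_j$ has winding number $n+m$. So by Lemma \ref{lem:type}, this braid has exponent sum
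\[ e_1=(k-1)(n+m)+k\bigl((n-1)(n+m)+d-1\bigr)=k(n^2+nm+d-1)-(n+m). \]

By Proposition \ref{prop:ends}, the rest of $\partial S_k$ is isotopic in the other face to the $m$ curves $x=\eta^k/w_j$, traversed backwards. These form a closed $m$-braid around the reversed core of that face. Reversing all the strands does not change the signs in a diagram, so the exponent sum of this braid is $e_2=km(m-1)$.

With these orientations, the cores of the two faces form a negative Hopf link, which is the closure of the $2$-braid $\sigma_1^{-2}$. The product framings of the faces are the zero framings of the cores. They agree with the blackboard framings in this braid diagram, since neither component passes over itself. Substituting our two braids for the two strands of $\sigma_1^{-2}$ therefore presents $\partial S_k$ as a closed braid. It has $kn+m$ strands and exponent sum $e_1+e_2-2knm$.
\end{proof}

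By Lemma \ref{lem:SB} and Propositions \ref{prop:cover} and \ref{prop:coverlink},
\[ 2k\nu+k(m-1)+(k-1)n\geq k(n^2+m^2-nm-m+d-1)-(n+m)-(kn+m). \]
This rearranges to
\[ 2\nu\geq n^2+m^2-nm-2n-2m+d-\frac{2m}{k}. \]
Letting $k\to\infty$ and using \eqref{eq:bezout}, we obtain $N\leq nm+2n+2m-d$. Together with Theorem \ref{thm:examples}, this proves Theorem \ref{thm:general}. \qed

\section{Proof of Theorem \ref{thm:exact}}\label{sec:exact}

Assume now that $n>m(m-1)$, which implies $n\geq m$. The idea is to realize $\partial S$ as the link at the origin of a rational curve together with the reversed lines $\ell_j$. We choose the curve so that, after blowing up, it has no other intersections with these lines.

\begin{construction}
Embed $\C^2$ in $\CP^2$ by $(x,y)\mapsto[x:y:1]$, and let $P_j:=[1:w_j:0]$ be the point at infinity of $\ell_j$. Put
\[ Z(t):=(1+t)\prod_{j=1}^m\Bigl(1-\frac{t^m}{w_j}\Bigr), \]
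and let $\Gamma\subset\CP^2$ be the image of $\CP^1$ under
\begin{equation}\label{eq:Gamma}
t\longmapsto[\,t^n:t^{n+m}:Z(t)\,].
\end{equation}
Our hypothesis says exactly that $\deg Z=m^2+1\leq n+m$.
\end{construction}

\begin{prop}\label{prop:Gamma}
The curve $\Gamma$ is rational of degree $n+m$, and it has the following properties.
\begin{enumerate}
\item It has a single branch at the origin. For small $r$, this branch meets $|x|=r$ in a curve of type $(n,n+m)$, and its $\delta$-invariant $\delta_0$ satisfies
\[ 2\delta_0=(n-1)(n+m-1)+d-1. \]
\item It has exactly $m$ branches at $P_j$, each smooth and transverse to $\ell_j$. It meets $\ell_j$ only at $P_j$ and at the origin.
\end{enumerate}
\end{prop}

\begin{proof}
The three polynomials in \eqref{eq:Gamma} have no common zero, and their maximal degree is $n+m$. Only $t=0$ maps to the origin. Near $t=0$, use the coordinate $\xi:=tZ(t)^{-1/n}$. Then $x=\xi^n$ and $y=\xi^{n+m}Z^{m/n}=\xi^{n+m}(1+O(\xi))$. If $d>1$, then $m\geq2$, so $Z=1+t+O(t^2)$ and
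\[ y=\xi^{n+m}\Bigl(1+\frac mn\,\xi+O(\xi^2)\Bigr). \]
Thus small circles $|\xi|=r^{1/n}$ give curves of type $(n,n+m)$. By Lemma \ref{lem:type}, the parametrization is injective near $t=0$. Since no other point maps to the origin, \eqref{eq:Gamma} is birational onto $\Gamma$, and so $\deg\Gamma=n+m$. The formula for $\delta_0$ follows from Lemma \ref{lem:type} and Remark \ref{rem:delta}(3).

The equation of $\ell_j$ pulls back to $t^n(t^m-w_j)$, which has the full degree $n+m$. Its $m$ nonzero roots are simple, and $Z$ vanishes at each of them, so they all map to $P_j$. This proves (2).
\end{proof}

\begin{notation}
Let $X$ be the blow-up of $\CP^2$ at $P_1,\dots,P_m$. Let $H$ be the class of a line and $E_1,\dots,E_m$ the exceptional classes. By Proposition \ref{prop:Gamma}, the proper transforms $\widetilde\Gamma$ and $\widetilde\ell_j$ have classes
\[ [\widetilde\Gamma]=(n+m)H-m\sum_jE_j,\qquad[\widetilde\ell_j]=H-E_j, \]
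and any two of these curves meet only at the origin. Let $\delta'$ be the sum of the $\delta$-invariants of the singular points of $\widetilde\Gamma$ other than the origin. By Remark \ref{rem:delta}(1),
\begin{equation}\label{eq:deltaprime}
\begin{aligned}
2\delta'&=(n+m-1)(n+m-2)-m^2(m-1)-2\delta_0\\
&=(m-1)(n+m-1-m^2)-(d-1).
\end{aligned}
\end{equation}
\end{notation}

\begin{prop}\label{prop:sphere}
The class
\[ A:=nH-(m-1)\sum_jE_j \]
is represented by a nodal sphere with $\nu+\delta'$ positive crossings.
\end{prop}

\begin{proof}
Give $\widetilde\Gamma$ its complex orientation and each $\widetilde\ell_j$ the opposite one. Their union is a cycle in the class $[\widetilde\Gamma]-\sum_j[\widetilde\ell_j]=A$. Perturb the singular points of $\widetilde\Gamma$ other than the origin into $\delta'$ positive crossings, away from the lines.

Let $D':=\{|x|\leq r,\ |y|\leq\rho r\}$ with $r$ small. Since $y/x=t^m\to0$ along $\Gamma$ at the origin, $\widetilde\Gamma$ leaves $D'$ through the face $|x|=r$, in a curve of type $(n,n+m)$. The lines leave $D'$ through the face $|y|=\rho r$. Scaling by $r/R$ carries $D$ to $D'$. By Proposition \ref{prop:ends} and Lemma \ref{lem:type}, it carries $\partial S$ to a link that is isotopic, as an oriented link, to the intersection of our cycle with $\partial D'$.

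Replace the part of the cycle inside $D'$ by the scaled copy of $S$, using a collar to carry out the isotopy. The homology class is unchanged because $D'$ is a ball. The source of the new surface is the planar surface $S$ with $m+1$ discs attached, so it is a sphere. Its crossings are those of $S$ together with the $\delta'$ positive ones above.
\end{proof}

\begin{prop}\label{prop:smoothcurve}
The class $A$ is represented by a smooth connected complex curve $C$, and
\[ 2\operatorname{genus}(C)=(n-1)(n-2)-m(m-1)(m-2). \]
\end{prop}

\begin{proof}
We have
\[ A=\bigl(n-m(m-1)\bigr)H+(m-1)\sum_j(H-E_j). \]
The linear systems $|H|$ and $|H-E_j|$ have no base points, so neither does $|A|$. Also $A\cdot A=n^2-m(m-1)^2>0$. By Bertini's theorems, a general member of $|A|$ is smooth and irreducible. The adjunction formula gives its genus.
\end{proof}

Lemma \ref{lem:thom} now gives $\nu+\delta'\geq\operatorname{genus}(C)$. Substituting \eqref{eq:deltaprime}, we find
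\begin{align*}
2\nu&\geq(n-1)(n-2)-m(m-1)(m-2)-(m-1)(n+m-1-m^2)+d-1\\
&=(n-1)(n-2)-(m-1)(n-m-1)+d-1\\
&=n^2+m^2-nm-2n+d.
\end{align*}
By \eqref{eq:bezout}, $N\leq nm+2n-d$. Theorem \ref{thm:examples} shows that this bound is attained, and Theorem \ref{thm:exact} is proved. \qed

\section{Failure of the formula for $n=m=2$}

The first pair of degrees not covered by Theorem \ref{thm:exact} is $(2,2)$, where $n=m(m-1)$ and $nm+2n-d=6$.

\begin{prop}\label{prop:22}
We have $\Vlog(2,2)=8$.
\end{prop}

\begin{proof}
The bound $n^2+m^2$ of \cite{KLP} gives $\Vlog(2,2)\leq8$. For the reverse inequality, take
\[ p(z)=4z+(z^2+1),\qquad q(z)=4z-(z^2+1),\qquad w=15. \]
The four roots of $z^2+1=\pm z$ are non-real and lie on the unit circle. At each of them $p\ol q=(4\pm1)(4\mp1)|z|^2=15$. For real $z$ the equation becomes $z^4-14z^2+16=0$, which has the four real roots $\pm\sqrt{7\pm\sqrt{33}}$.
\end{proof}

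Thus $\Vlog(n,2)=4n-\gcd(n,2)$ for $n\geq3$, and the threshold in Theorem \ref{thm:exact} is best possible for $m=2$. We do not know whether the formula $\Vlog(n,m)=nm+2n-d$ holds for all $n>m$. By Theorem \ref{thm:general}, it is never off by more than $2m$.

\end{document}
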